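\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bU}{\mathbf U}
\newcommand{\bj}{\mathbf j}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\sh}{\Gamma_{\rm sh}}
\newcommand{\tdet}{\theta_{\rm det}}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Classification of subsonic detached shocks past a blunt body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A uniform supersonic stream meets a prescribed symmetric blunt body, which coincides with a wedge of half-angle $\theta_w$ outside a bounded set. We classify the symmetric steady potential flows that are uniformly subsonic behind a detached shock. The incoming Mach number is arbitrary, and the body need not be convex. Such flows exist if and only if $\theta_w$ does not exceed the detachment angle, and each is determined by its detached distance $d$. Below the detachment angle, the flows tending to the strong shock state exist exactly for $d$ greater than a critical value $d_*$. As $d\downarrow d_*$, they either become sonic on the body or converge to the unique flow tending to the weak shock state. The second case occurs for every sufficiently blunt body at large Mach numbers. We also find the far-field shape of the shock and, for convex bodies, a necessary and sufficient condition for its convexity.
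\end{abstract}
\maketitle

\section{The detached shock problem and its background}

Fix an adiabatic exponent $\gamma>1$ and a Bernoulli constant $B_0>0$. The density $\rho$ and the velocity $\bu=(u_1,u_2)$ of a steady irrotational flow of polytropic gas in the $(x,y)$-plane satisfy
\begin{equation}\label{euler}
\Div(\rho\bu)=0,\qquad \partial_xu_2-\partial_yu_1=0,\qquad \frac12|\bu|^2+\frac{\rho^{\gamma-1}}{\gamma-1}=B_0 .
\end{equation}
We write $q=|\bu|$ for the speed, $c=\rho^{(\gamma-1)/2}$ for the sound speed and $M=q/c$ for the Mach number. The incoming flow is a constant state $(\rho_\infty,u_\infty,0)$ with Mach number $M_\infty>1$. We study the following question.

\medskip\noindent
\textbf{Problem I.} \emph{Given the incoming flow and a blunt body, find all flows past the body that have a detached shock and are subsonic behind it.}
\medskip

For the sharp wedge $W_0=\{x\ge |y|\cot\theta_w\}$, with $\theta_w$ less than the detachment angle $\tdet$, the shock polar provides two straight attached shocks, the strong one and the weak one. For the stability and uniqueness of attached transonic shocks, see \cite{CCF,FLY} and the references there. Detached shocks ahead of $W_0$ were constructed in bounded domains by Chen, Christoforou and Jegdi\'c \cite{CCJ}.

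\medskip\noindent
\textbf{\emph{Motivation.}} Two existence theorems for blunt bodies are closest to this paper.

Bae and Xiang \cite{BX} fix a convex body and a detached distance $d$. For $M_\infty$ sufficiently large, depending on $d$ and on the body, they construct a subsonic flow that tends to the strong shock state at infinity. Their argument is a perturbation from $M_\infty=\infty$. They leave open the uniqueness of this flow and the limit of the distance between its shock and a straight one.

Elling \cite{E2} has recently shown that for each $M_\infty>1$ there are infinitely many convex bodies that admit a subsonic flow tending to the weak shock state. His proof works in the mass flux plane, and it does not treat a prescribed body. He also proves that for such flows past strictly convex bodies the velocity is an injective function of position. The corresponding analysis of the strong type is left open there.

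We solve Problem I, in the class of symmetric and uniformly subsonic flows, for every $M_\infty>1$ and every body of the following kind.

\begin{definition}\label{def-body}
A blunt body with half-angle $\theta_w\in(0,\frac\pi2)$ is a set $W_b=\{x\ge b(y)\}$, where $b\in C^3(\R)$ is even and $b(y)=|y|\cot\theta_w$ for $|y|\ge h_0$, with some $h_0>0$. We put $b_0=b(0)$, $\Gamma_b=\partial W_b$ and $\Gamma_0=\Gamma_b\cap\{|y|\le h_0\}$.
\end{definition}

This is the class of \cite{BX} without the assumptions of monotonicity and convexity. The bodies in \cite{E2} are only asymptotic to a wedge in slope, so the theorems of that paper are not contained in ours. In precise form, Problem I reads as follows.

\medskip\noindent
\textbf{Problem II.} \emph{Given $M_\infty>1$ and $W_b$, find all solutions in the sense of Definition \ref{def-sol}.}
\medskip

The main theorem is stated in Section \ref{s2}. Section \ref{s3} contains the a priori estimates. Section \ref{s4} contains the key observation: on the boundary of the common domain of two solutions, the difference of the potentials and the difference of the stream functions have the same sign. This forces any two solutions to be ordered. The same observation gives the invertibility of the linearized problem, so that existence follows by continuation in Section \ref{s5}. Convexity is treated in Section \ref{s6}, and large Mach numbers in Section \ref{s7}.

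Several of our tools are classical. The use of quasiconformal maps for subsonic flow, and the continuation of a flow up to a critical parameter, go back to Bers \cite{Bers} and Finn--Gilbarg \cite{FG}. Lemma \ref{sign} uses Carleman's differential inequality, Lemma \ref{asym} is an expansion of Kondrat'ev type \cite{Kon}, and Lemma \ref{large} uses a cone barrier as in Miller \cite{Mil}. That corner exponents distinguish weak from strong shocks is known from \cite{E1,CCF}. Section \ref{s6} adapts the use of extrema and level sets in \cite{CFX,BX,E2}.

\section{Preliminaries and the main theorem}\label{s2}

\subsection{Basic definitions}
The last equation of \eqref{euler} defines $\rho=\rho(q)$. Set
\begin{gather*}
\bj(\bu)=\rho(|\bu|)\bu,\qquad \cA(\bu)=D\bj(\bu)=\rho\Big(I-\frac{\bu\otimes\bu}{c^2}\Big),\\
q_*^2=\frac{2(\gamma-1)B_0}{\gamma+1},\qquad m_*=\rho(q_*)q_* .
\end{gather*}
The flow is subsonic exactly when $q<q_*$. In that range $\cA$ is positive definite, and $|\bj|$ is an increasing function of $q$ with values below $m_*$. We label the incoming flow by its mass flux $m=\rho_\infty u_\infty\in(0,m_*)$. Then $u_\infty>q_*$, and $M_\infty\to\infty$ means $m\to0$.

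\begin{definition}\label{def-sol}
A \emph{solution} is a pair $(f,\bu)$ with the following properties.
\begin{itemize}
\item[$(S_1)$] The function $f\in C^1(\R)$ is even, and $f<b$. We write $\sh=\{x=f(y)\}$, $\Omega=\{f(y)<x<b(y)\}$ and $\Omega^+=\Omega\cap\{y>0\}$.
\item[$(S_2)$] The velocity $\bu\in C^0(\overline\Omega)\cap C^1(\Omega)$ solves \eqref{euler}, $u_1$ is even and $u_2$ is odd in $y$, and $\sup_\Omega q<q_*$.
\item[$(S_3)$] On $\Gamma_b$, $\bu\cdot(1,-b')=0$.
\item[$(S_4)$] On $\sh$, $\bj(\bu)\cdot(1,-f')=m$ and $\bu\cdot(f',1)=u_\infty f'$.
\end{itemize}
Its \emph{detached distance} is $d=b_0-f(0)$.
\end{definition}

Here $(S_4)$ is the Rankine--Hugoniot condition. The entropy condition holds automatically, because $\rho>\rho(q_*)>\rho_\infty$. Nothing is assumed about a limit at infinity.

\subsection{Attached oblique shocks past $W_0$}
We use the following known description of the shock polar; see \cite[Theorem 1]{E1}, \cite[Appendix A]{BCF} and the summary in \cite[Section 4]{E2}.

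\begin{lemma}\label{polar}
Let $s_M=(M_\infty^2-1)^{1/2}$. With $f'=s$, the equations in $(S_4)$ have a solution with $\rho>\rho_\infty$ if and only if $|s|<s_M$. It is unique, and has the form
\[
\bU(s)=(u_\infty-\lambda(s),\,s\lambda(s)),\qquad 0<\lambda<u_\infty,
\]
where $\lambda$ is even in $s$ and smooth in $(s,m)$. We have $\frac{d}{ds}|\bU|>0$ for $s>0$. There are $0<s_{\rm det}<s_*<s_M$ such that $|\bU(s_*)|=q_*$ and the angle $\Theta=\arg\bU$ satisfies
\[
\Theta'>0\ \text{ on }[0,s_{\rm det}),\qquad \Theta'<0\ \text{ on }(s_{\rm det},s_M),\qquad \Theta(0)=\Theta(s_M-)=0 .
\]
\end{lemma}

The detachment angle $\tdet=\Theta(s_{\rm det})$ is continuous in $m$. If $\theta_w<\tdet$, the equation $\Theta(s)=\theta_w$ has two roots $s_{\rm st}<s_{\rm wk}$. We put $\bu_{\rm st}=\bU(s_{\rm st})$, $\bu_{\rm wk}=\bU(s_{\rm wk})$ and $q_{\rm st}=|\bu_{\rm st}|$. A solution is of \emph{strong type} if $\bu\to\bu_{\rm st}$ as $y\to+\infty$, and of \emph{weak type} if $\bu\to\bu_{\rm wk}$.

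As $m\to0$ we have $u_\infty\to\sqrt{2B_0}$. The implicit function theorem, applied to $\bj(\bU)\cdot(1,-s)=m$ at $m=0$, gives
\begin{equation}\label{hyp}
\lambda(s)\to\frac{\sqrt{2B_0}}{1+s^2}\ \text{ in }C^\infty_{\rm loc},\qquad s_*^2\to\frac{\gamma-1}{2},\qquad \cot^2\Theta(s_*)\to\frac{\gamma-1}2 .
\end{equation}

For $0<s<s_*$, let $\rho$ and $M$ be those of the state $\bU(s)$, and define
\begin{equation}\label{mu}
\kappa=\sqrt{1-M^2},\qquad \delta=\arctan\frac s\kappa,\qquad \omega=\arctan\frac{\kappa\rho_\infty}{\rho s},\qquad \mu(s)=\frac\delta\omega .
\end{equation}

\begin{lemma}\label{expo}
The numbers $\Theta'(s)$, $\ \kappa^2\rho_\infty/\rho-s^2$ and $1-\mu(s)$ have the same sign.
\end{lemma}

\begin{proof}
Let $\mathbf n=(1,-s)$ and $\mathbf t=(s,1)$. We have $\bU\cdot\mathbf n=m/\rho$ and $\bU\cdot\mathbf t=su_\infty$. Differentiating $(S_4)$ in $s$ gives $\mathbf n\cdot\cA\bU'=\rho s\lambda$ and $\mathbf t\cdot\bU'=\lambda$. Hence $\mathbf N=\cA\mathbf n-\rho s\mathbf t$ is orthogonal to $\bU'$. Both $\mathbf N$ and $(U_2',-U_1')$ have a positive product with $\mathbf n$, so they are positive multiples of each other. Therefore $\Theta'$ has the sign of
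\[
\bU\cdot\mathbf N=\rho u_\infty(\kappa^2\rho_\infty/\rho-s^2)=\rho u_\infty\kappa s(\tan\omega-\tan\delta).\qedhere
\]
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\gamma>1$, $B_0>0$ and $M_\infty>1$, and let $W_b$ be as in Definition \ref{def-body}.
\begin{itemize}
\item[(a)] \emph{(Existence and uniqueness)} A solution exists if and only if $\theta_w\le\tdet$. In that case there is one for every sufficiently large $d$. Distinct solutions have disjoint shocks. In particular, a solution is determined by $d$.
\end{itemize}
In {\rm(b)--(d)}, assume that $\theta_w<\tdet$.
\begin{itemize}
\item[(b)] \emph{(Classification)} Every solution is of strong or of weak type. There is $d_*>0$ such that a solution $(f_d,\bu_d)$ of strong type with detached distance $d$ exists if and only if $d>d_*$. Exactly one of the following holds.
\begin{itemize}
\item[(S)] The maximal Mach number of $\bu_d$ on $\Gamma_0$ tends to $1$ as $d\downarrow d_*$, and there is no solution of weak type.
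\item[(W)] There is exactly one solution of weak type. Its detached distance is $d_*$, and $(f_d,\bu_d)$ converges to it locally as $d\downarrow d_*$.
\end{itemize}
\item[(c)] \emph{(Far field)} With $\mu=\mu(s_{\rm st})\in(0,1)$ from \eqref{mu} and some $\eps>0$,
\[
f_d(y)=s_{\rm st}y+A(d)y^{\mu}+O(y^{\mu-\eps})\qquad\text{as }y\to+\infty .
\]
The function $A$ is strictly decreasing. If $A(d)=0$, then $f_d=s_{\rm st}y+O(1/y)$. A solution of weak type has $f=s_{\rm wk}y+O(1/y)$.
\item[(d)] \emph{(Convexity)} Let $b$ be convex. Then a shock of weak type is strictly convex. There is $d_c\in[d_*,\max\{d_*,b_0\}]$ such that, for $d>d_*$,
\[
f_d\text{ is strictly convex}\iff A(d)\le0\iff d\ge d_c .
\]
For $d_*<d<d_c$, the slope $f_d'$ increases strictly on an interval $[0,y_1]$ and decreases strictly on $[y_1,\infty)$.
\item[(e)] \emph{(Large Mach numbers)} Fix $b$ and let $M_\infty\to\infty$. Then $\theta_w<\tdet$ eventually, and $d_*\to b_0-\min b$. If $b$ is convex, then $d_*\to0$ and $d_c\to b_0$. For all large $M_\infty$, case {\rm(W)} holds if $\sup(b')^2<\frac{\gamma-1}2$, and case {\rm(S)} holds if $\cot^2\theta_w>\frac{\gamma-1}2$.
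\end{itemize}
\end{theorem}

\begin{remark}\rm
(1) The solutions of \cite[Theorem 2.13(a)]{BX}, reflected across the $x$-axis, satisfy Definition \ref{def-sol}. They are therefore unique and belong to the family in (b). Their existence is proved again here, independently of \cite{BX}. By (c), $f_d-s_{\rm st}y$ is unbounded except for at most one $d$. This settles the two points left open in \cite[Remark 2.14(1)]{BX}.

(2) For convex $b$ we have $\sup|b'|=\cot\theta_w$. So (e) gives a bow shock of weak type for \emph{every} convex body with $\cot^2\theta_w<\frac{\gamma-1}{2}$ at large Mach numbers, and the constant is sharp. Whenever a solution of weak type exists, it is the solution closest to the body.

(3) Theorem 2.13(b) of \cite{BX} asserts convexity for every fixed $d>0$ once $M_\infty$ is large. By (d) and (e), this is true for $d\ge b_0$ and false for $0<d<b_0$. Note that $b_0>0$ for a convex body.

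(4) We make no claim about nonsymmetric flows, flows with supersonic zones behind the shock, or dynamical stability.
\end{remark}

\section{Stream function formulation and a priori estimates}\label{s3}

Let $(f,\bu)$ be a solution, and put $\nabla^\perp=(\partial_y,-\partial_x)$. There are an even potential $\varphi$ and an odd stream function $\psi$ with $\nabla\varphi=\bu$ and $\nabla^\perp\psi=\bj$, such that
\begin{equation}\label{bc}
\varphi=u_\infty x,\quad \psi=my\quad\text{on }\sh,\qquad\qquad \psi=0\quad\text{on }\Gamma_b\text{ and on }\{y=0\}.
\end{equation}
Both functions are smooth in $\Omega$ and solve the uniformly elliptic equation
\begin{equation}\label{eq}
\textstyle\sum_{i,k}\cA_{ik}(\bu)\,\partial_{ik}w=0 .
\end{equation}
On $\sh$ we have $\bu=\bU(f')$ and $|f'|<s_*$. The gap $\ell=b-f$ is therefore Lipschitz. Since $|\nabla\psi|\le m_*$, \eqref{bc} gives
\begin{equation}\label{gap}
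m|y|\le m_*\ell(y).
\end{equation}
We write $P_0=(b_0,0)$, $P_1=(f(0),0)$ and $r=1+|y|$. By symmetry and $(S_3)$, $\bu(P_0)=0$. Hence $\bu$ is not constant.

\subsection{Local estimates}
The matrix $\nabla\bu$ lies in the plane of symmetric matrices $H$ with $\operatorname{tr}(\cA H)=0$. On this plane,
\begin{equation}\label{qr}
|H|^2\le -C\det H .
\end{equation}
So $(u_1,-u_2)$ is quasiregular. We recall that a quasiregular map of a plane domain is either constant or open \cite[\S5.5]{AIM}.

Let $(G,K)$ be smooth coordinates on a part of the velocity plane, and put $g=G(\bu)$. By \eqref{qr}, the map $H\mapsto H\nabla G$ is an isomorphism of the above plane onto $\R^2$. Thus $\nabla\bu$ is a linear function of $\nabla g$ with coefficients smooth in $\bu$. In particular $\nabla^\perp[K(\bu)]=\mathcal B(\bu)\nabla g$ for a smooth matrix $\mathcal B$. By \eqref{qr}, $\mathcal B$ is positive definite after a possible change of the sign of $K$. Hence
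\begin{equation}\label{geq}
\Div(\mathcal B(\bu)\nabla g)=0,\qquad |\nabla\bu|\le C|\nabla g| .
\end{equation}

\begin{lemma}\label{local}
Let $\sup q\le q_1<q_*$ and $m\le m_1<m_*$. For $z=(x,y)\in\overline\Omega$, put $R=\min\{\ell(y),1+|y|\}$. Then
\[
R|\nabla\bu|+R^{3/2}[\nabla\bu]_{C^{1/2}}\le C\qquad\text{in }\Omega\cap B_{c_0R}(z).
\]
Moreover, $f$ is smooth, and $R^k|\nabla^k\bu(z)|\le C_k$ for all $k$ if $b(y)-x\ge\ell(y)/3$. The constants depend only on $\gamma,B_0,q_1,m_1,h_0$ and a bound for $\|b'\|_{C^2}$.
\end{lemma}

\begin{proof}
Rescale by $R$. A small ball meets at most one of $\sh$ and $\Gamma_b$, and the rescaled wall is bounded in $C^3$. In the interior and at the wall, $\psi$ has bounded gradient and solves the quasilinear equation \eqref{eq}, with $\psi=0$ on the wall. The claim there follows from the H\"older gradient estimates \cite[Theorems 9.31, 13.6]{GT} and the Schauder estimates.

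Near the shock we argue as follows. Extend $\lambda$ smoothly from $[-s_*,s_*]$ to $\R$. By \eqref{hyp}, this can be done with bounds uniform in $m\le m_1$. The functions
\begin{equation}\label{G}
K(\bu)=\frac{u_2}{u_\infty-u_1},\qquad G(\bu)=u_\infty-u_1-\lambda(K(\bu))
\end{equation}
are coordinates on the disc $q\le q_*$. On $\sh$ we have $G(\bu)=0$ and $K(\bu)=f'$. Thus $g=G(\bu)$ is a bounded solution of \eqref{geq} that vanishes continuously on a Lipschitz graph. Caccioppoli's inequality for $(\pm g-\eps)^+$ shows that $g\in H^1$ up to the graph. By \cite[Theorem 8.29]{GT}, $g$ is bounded in $C^\beta$ for some $\beta>0$. Caccioppoli's inequality and \eqref{geq} then give $\int_{B_t\cap\Omega}|\nabla\bu|^2\le Ct^{2\beta}$. By Morrey's lemma $\bu\in C^\beta$, and so $f\in C^{1,\beta}$. Now \cite[Corollary 8.36]{GT} gives $g\in C^{1,\beta}$. Hence $\bu\in C^{1,\beta}$ and $f\in C^{2,\beta}$. The higher derivatives follow by repeated Schauder estimates.
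\end{proof}

\subsection{The state at infinity}

\begin{lemma}\label{far}
For every solution, there is a root $\bar s\in(0,s_*)$ of $\Theta(s)=\theta_w$ such that
\[
|\bu-\bar\bu|+y|\nabla\bu|+|f'-\bar s|+y|f''|\to0\quad\text{as }y\to+\infty,\qquad\text{where }\bar\bu=\bU(\bar s).
\]
In particular $\theta_w\le\tdet$. If $\theta_w<\tdet$, the left side is $O(y^{-\eps})$ for some $\eps\in(0,1)$.
\end{lemma}

\begin{proof}
\textbf{1.} By \eqref{gap}, $\ell(y)$ is comparable to $y$ for $y\ge h_0$. Let $v_1,v_2$ be the components of $\bu$ along and normal to the flat part of the wall. Apply \eqref{qr} and Stokes' theorem in $\Omega\cap\{h_0<y<Y\}$. This bounds $\int|\nabla\bu|^2$ by $C|\oint v_1\,dv_2|$. The wall contributes nothing. The two horizontal segments contribute $O(1)$, by Lemma \ref{local}. On the shock, $v_1\,dv_2$ is the differential of a bounded function of $f'$. Therefore
\[
E(Y):=\int_{\Omega\cap\{y>Y\}}|\nabla\bu|^2<\infty .
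\]
Interpolation with Lemma \ref{local} gives $y|\nabla\bu|\le CE(y/2)^{\vartheta}$ for large $y$ and some $\vartheta>0$. So the oscillation of $\bu$ on the segment at height $y$ tends to zero. At one end of this segment $v_2=0$, and at the other $\bu=\bU(f'(y))$. Hence $\Theta(f'(y))\to\theta_w$. There are at most two roots and $f'$ is continuous, so $f'$ converges to one of them. The estimate of $f''$ follows from $f'=K(\bu)$.

\textbf{2.} If $\theta_w<\tdet$, then $\Theta'(\bar s)\ne0$. So $(G,v_2)$ are coordinates near $\bar\bu$, with $G$ from \eqref{G}. The form $G\,dv_2$ vanishes along the shock and along the wall. Thus, for large $Y$,
\[
E(Y)\le C\Big|\int_{y=Y}G\,dv_2\Big|\le C\Big(\int_{y=Y}|\nabla\bu|\Big)^2\le -CYE'(Y).
\]
Hence $E$ decays like a power of $Y$, and so does $y|\nabla\bu|$. Integration gives the remaining estimates.
\end{proof}

\subsection{Maximum principles}

\begin{lemma}\label{signs}
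For every solution, $0<\psi<my$ and $u_2>0$ in $\Omega^+$, and $f'(y)>0$ for $y>0$. The only zero of $\bu$ in $\overline\Omega$ is $P_0$. Furthermore,
\begin{equation}\label{dlow}
d>b_0-\min b,\qquad d\ge \frac{m^2}{2m_*^2\sup b''}.
\end{equation}
\end{lemma}

\begin{proof}
For large $y$ we have $\psi_x=-\rho u_2<0$ by Lemma \ref{far}, so $0\le\psi\le my$ there. The maximum principle for \eqref{eq} gives $0<\psi<my$ in $\Omega^+$. By Hopf's lemma, $u_2>0$ on the shock and on the wall for $y>0$, and $u_1>0$ on the axis between $P_1$ and $P_0$. Hence $f'=K(\bu)>0$ for $y>0$. The maximum principle for \eqref{geq} with $g=u_2$ gives $u_2>0$ in $\Omega^+$.

Since $f(0)\le f<b$, the first inequality in \eqref{dlow} holds. By \eqref{gap}, we also have $my/m_*\le d+\frac12y^2\sup b''$ for all $y\ge0$. Optimizing in $y$ gives the second.
\end{proof}

For the continuation argument we embed $b$ in the family
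\[
b^\theta=\frac{\cot\theta}{\cot\theta_w}\,b,\qquad 0<\theta<\frac\pi2 .
\]
Suppose that $(m,\theta)$ stays in a compact subset of $(0,m_*)\times(0,\frac\pi2)$ and that $d$ is bounded above. By \eqref{gap}, \eqref{dlow} and the Lipschitz bound for $\ell$, the ratio $\ell/r$ is then bounded above and below by positive constants. Lemma \ref{local} now yields:
\begin{itemize}
\item[(C)] \emph{Let a sequence of solutions satisfy $\sup q\le q_1<q_*$, and let its parameters $(m,\theta,d)$ converge in $(0,m_*)\times(0,\frac\pi2)\times\R$. Then a subsequence converges locally in $C^1$ to a solution with the limiting parameters and with $\sup q\le q_1$.}
\end{itemize}
Here the domains are identified by affine maps of their horizontal segments.

\begin{lemma}\label{speed}
The speed $q$, as a function on $\overline\Omega$, has no local maximum outside $\Gamma_0$. Consequently
\begin{equation}\label{supq}
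\sup_\Omega q=\max\Big\{|\bar\bu|,\ \max_{\Gamma_0}q\Big\}.
\end{equation}
If $b$ is convex, then $P_0$ is the only local minimum of $q$.
\end{lemma}

\begin{proof}
The map $\bu$ is open and has no zero in $\Omega$, so $q$ has no interior local extremum. Away from $P_0$, \eqref{geq} holds locally for $g=q$. By Hopf's lemma, the inner normal derivative of $q$ is negative at a boundary local maximum, and positive at a boundary local minimum other than $P_0$.

Differentiating $(S_3)$ along the wall, and using irrotationality, we find that the inner normal derivative of $q$ there equals $-b''(1+b'^2)^{-3/2}q$. This excludes maxima on the flat part. If $b''\ge0$, it also excludes minima on $\Gamma_b\setminus\{P_0\}$.

Consider an extremum on $\sh\setminus\{P_1\}$. There $\frac d{dy}|\bU(f')|=0$ and $f'\ne0$, so $f''=0$. Thus the tangential derivative of $\bu$ vanishes. By \eqref{qr}, $\nabla\bu=0$, which contradicts Hopf's lemma.

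Finally, $P_1$ is not a local maximum, because $|\bU(f')|>|\bU(0)|$ for $y\ne0$. At $P_1$ we have
\[
(1-M^2)\,\partial_xq=-\partial_yu_2=-\lambda(0)f''(0)\le0,
\]
so it is not a local minimum either.
\end{proof}

\begin{lemma}\label{large}
Let $q_1<q_*$, and let $(m,\theta)$ range over a compact subset of $(0,m_*)\times(0,\frac\pi2)$. There is $\bar d$ such that every solution for $(m,b^\theta)$ with $\sup q\le q_1$ and $d\ge\bar d$ satisfies $\sup q=|\bar\bu|$.
\end{lemma}

\begin{proof}
Let $L_1=y$ and $L_2=C_0+y\cot\theta-x$, where $C_0$ is so large that $L_2\ge1+b^\theta(y)-x$ for $y\ge0$. Then $\psi\le m_*\min\{L_1,L_2\}$ in $\Omega^+$. Put $W=(L_1L_2)^{\frac12+\eps}$ and $p_i=\nabla L_i/L_i$. We compute
\[
\nabla^2W=(\tfrac12+\eps)\,W\big[\eps\,(p_1+p_2)^{\otimes2}-\tfrac12(p_1-p_2)^{\otimes2}\big].
\]
The directions of $p_1$ and $p_2$ are fixed and independent, so $|p_1+p_2|\le C|p_1-p_2|$. Hence $W$ is a supersolution of \eqref{eq} for a small $\eps\in(0,\frac12)$ independent of $d$.

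On the shock, $L_2\ge\ell(y)\ge d-Cy$. So $\max\{L_1,L_2\}\ge c_0d$ on the shock, and also for $y\ge d$. Since $\min\{L_1,L_2\}\le W\max\{L_1,L_2\}^{-2\eps}$, the maximum principle gives $\psi\le Cd^{-2\eps}W$ in $\Omega^+$. On a fixed neighborhood of $\Gamma_0$, $\nabla^2\psi$ is bounded independently of large $d$, by Lemma \ref{local}. By interpolation, $\max_{\Gamma_0}q\to0$ uniformly as $d\to\infty$. As $|\bar\bu|\ge|\bU(0)|$ is bounded below, the claim follows from \eqref{supq}.
\end{proof}

\section{Comparison and far-field behavior (Proof of Theorem \ref{main}(c))}\label{s4}

\subsection{A sign lemma}
Let $g<b$ be an even Lipschitz function such that $g(y)/y$ has a limit in $[0,\cot\theta_w)$ as $y\to+\infty$. Put $D=\{g(y)<x<b(y)\}$ and $D^+=D\cap\{y>0\}$. We consider functions $\Phi,\Psi\in C^1(\overline D)\cap C^2(D)$ with bounded gradients, $\Phi$ even and $\Psi$ odd in $y$, such that
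\begin{equation}\label{RH}
\nabla^\perp\Psi=B\nabla\Phi\ \text{ in }D,\qquad \Psi=0\ \text{ on }\Gamma_b,\qquad \Psi=k(y)\Phi\ \text{ on }\{x=g(y)\}.
\end{equation}
We assume that $k$ is bounded and that $k\ge0$ for $y\ge0$. The matrix $B$ is assumed to be symmetric, bounded, Lipschitz and uniformly positive definite. As $y\to+\infty$, it is assumed to converge to a matrix $\bar B$ having $(\cos\theta_w,\sin\theta_w)$ as an eigenvector.

Let $\beta_1$ be the corresponding eigenvalue of $\bar B$, and $\beta_2$ the other one. Define
\begin{equation}\label{zeta}
\begin{split}
\zeta&=(x\cos\theta_w+y\sin\theta_w)+i\sqrt{\beta_1/\beta_2}\,(y\cos\theta_w-x\sin\theta_w),\\
F&=\Phi+i\Psi/\sqrt{\beta_1\beta_2}.
\end{split}
\end{equation}
The map $F$ is quasiregular, and $|F_{\bar\zeta}|\le C|B-\bar B|\,|F_\zeta|$. In the $\zeta$-plane, $D^+$ is asymptotic to a sector $0<\arg\zeta<\omega$ with $\omega<\frac\pi2$.

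\begin{lemma}\label{sign}
Suppose that $\Phi$ is not constant. After multiplying $(\Phi,\Psi)$ by $-1$ if necessary, we have $\Phi>0$ and $\Psi>0$ in $D^+$. If in addition $g\in C^2$, then $\Phi>0$ on $\overline D$, and $\Phi\ge\Phi(P_0)$ on $\Gamma_b$.
\end{lemma}

\begin{proof}
\textbf{1.} Write $F^2=P+iQ$, and let $J\ge0$ be the Jacobian of $F^2$ in the variable $\zeta=Re^{i\phi}$. By \eqref{RH}, $Q\ge0$ on $\partial D^+$. So $Q^-=\max\{-Q,0\}$ vanishes there. Let $I(R)$ be the integral of $J$ over $D^+\cap\{|\zeta|<R,\ Q<0\}$, and fix $\omega'\in(\omega,\frac\pi2)$. For almost all large $R$, Stokes' theorem and Wirtinger's inequality on $0<\phi<\omega'$ give
\[
I(R)=\int_{|\zeta|=R}Q^-\,dP\le\frac{\omega'}{2\pi}\int_{\{|\zeta|=R,\ Q<0\}}(P_\phi^2+Q_\phi^2)\,d\phi\le\Big(\frac{\omega'}{2\pi}+o(1)\Big)RI'(R).
\]
The last step uses $|F_{\bar\zeta}|=o(|F_\zeta|)$. If $I\not\equiv0$, it follows that $I(R)\ge c_0R^p$ for large $R$, with some $p>4$. But $\nabla F$ is bounded, so $I(R)=O(R^4)$. Thus $I\equiv0$. Then $\nabla Q^-=0$, and so $Q\ge0$ in $D^+$. Since $F$ is open, $Q>0$ in $D^+$. As $D^+$ is connected, the first claim follows.

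\textbf{2.} We have $\Div(B\nabla\Phi)=0$ and $\Phi\ge0$, so $\Phi>0$ in $D$. Let $g\in C^2$, and suppose that $\Phi$ vanishes at a boundary point. Its tangential derivative vanishes there. Since $|\Psi|\le C|\Phi|$ on $\partial D$, so does that of $\Psi$. The latter is the conormal derivative of $\Phi$, and this contradicts Hopf's lemma.

Let $\tau$ be the upward unit tangent of $\Gamma_b$. For $y>0$, the positivity of $\Psi$ gives $\nabla^\perp\Psi=|\nabla\Psi|\tau$ on $\Gamma_b$. Hence $\partial_\tau\Phi=|\nabla\Psi|\,\tau\cdot B^{-1}\tau\ge0$, which proves the last claim.
\end{proof}

\begin{proposition}\label{order}
Let $(f,\bu)$ and $(\hat f,\hat\bu)$ be distinct solutions for the same incoming flow and the same body. After interchanging them if necessary,
\[
f>\hat f\ \text{ on }\R,\qquad |\bu|\ge|\hat\bu|\ \text{ on }\Gamma_b,\qquad \inf_{\Gamma_b}(\varphi-\hat\varphi)>0 .
\]
In particular, a solution of weak type has a smaller detached distance than every solution of strong type.
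\end{proposition}

\begin{proof}
Take $g=\max\{f,\hat f\}$, $\Phi=\varphi-\hat\varphi$, $\Psi=\psi-\hat\psi$ and
\[
B=\int_0^1\cA\big(\hat\bu+t(\bu-\hat\bu)\big)\,dt .
\]
Both velocities are parallel to the wall at infinity, so $B$ has the required properties. If $f(y)\ge\hat f(y)$, then \eqref{bc} gives, at the point $(f(y),y)$,
\begin{equation}\label{diff}
\Phi=\int_{\hat f(y)}^{f(y)}(u_\infty-\hat u_1)\,dx,\qquad \Psi=\int_{\hat f(y)}^{f(y)}\hat\rho\,\hat u_2\,dx .
\end{equation}
If $f(y)\le\hat f(y)$, the same formulas hold at $(\hat f(y),y)$, with $\bu$ in place of $\hat\bu$. The first integrand is at least $u_\infty-q_*>0$. The second is positive for $y>0$, by Lemma \ref{signs}. So \eqref{RH} holds, and on $\{x=g(y)\}$ the function $\Phi$ has the sign of $f-\hat f$.

If $\Phi$ were constant, then $\Psi=0$, and \eqref{diff} would give $f=\hat f$ and $\bu=\hat\bu$. So Lemma \ref{sign} applies, and we may assume $\Phi,\Psi>0$ in $D^+$. Then $f\ge\hat f$, and $g=f$ is smooth. The second part of the lemma gives the first and third inequalities. Since $\psi>\hat\psi>0$ in $D^+$ and both vanish on the wall, $|\bj(\bu)|\ge|\bj(\hat\bu)|$ there. This gives the second inequality. The last statement follows from $s_{\rm wk}>s_{\rm st}$.
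\end{proof}

\subsection{The expansion at infinity}
Let $\theta_w<\tdet$, and fix a solution. Bars denote values at the state $\bar\bu$, and $\kappa,\delta,\omega,\mu$ are given by \eqref{mu} at $s=\bar s$. For $\bar B=\cA(\bar\bu)$ we have $\beta_1=\bar\rho\kappa^2$ and $\beta_2=\bar\rho$. The components of $(\bar s,1)$ along and normal to the wall are $\bar su_\infty/\bar q$ and $m/(\bar\rho\bar q)$. So the ray $\{x=\bar sy,\ y>0\}$ is $\arg\zeta=\omega$, and the two uses of the letter $\omega$ agree.

\begin{lemma}\label{asym}
Let $\Phi,\Psi$ have bounded gradients and satisfy \eqref{RH} in the part of $\Omega$ where $y$ is large. Suppose that
\[
|B-\cA(\bar\bu)|+|k-\bar\rho\bar s|+y|k'|=O(y^{-\eps}).
\]
Then $F=a\zeta^\mu+O(|\zeta|^{\mu-\eps'})$ for some $a\in\R$ and $\eps'>0$. If $a=0$, then $F=O(1/|\zeta|)$.
\end{lemma}

\begin{proof}
\textbf{1.} Write $\zeta=e^{t+i\phi}$. The shock is a curve $\phi=\omega(t)$. On it, $F\in e^{i\delta(t)}\R$ with $\tan\delta(t)=k/(\bar\rho\kappa)$. The functions $\omega(t)-\omega$ and $\delta(t)-\delta$, and their derivatives, are $O(e^{-\eps t})$; here we decrease $\eps$, if needed, to that of Lemma \ref{far}. Put
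\[
\sigma=\frac{\omega\phi}{\omega(t)}\in[0,\omega],\qquad Z(t,\sigma)=e^{-\mu t-i\sigma\delta(t)/\omega}F .
\]
Then $Z$ is real for $\sigma=0$ and for $\sigma=\omega$. Extend it by $Z(t,-\sigma)=\overline{Z(t,\sigma)}$ to a $2\omega$-periodic function of $\sigma$. The function $H=Z_t+iZ_\sigma$ satisfies
\begin{equation}\label{H}
|H|\le Ce^{-\eps t}(|Z|+|\nabla Z|).
\end{equation}
For large $T$, the Calder\'on--Zygmund inequality and \eqref{H} bound the $W^{1,4}$ norm of $Z$ on $\{T<t<T+1\}$ by its $L^2$ norm on $\{T-1<t<T+2\}$.

\textbf{2.} Let $\|\cdot\|_T$ be the $L^2$ norm on $\{T<t<T+1\}$. Suppose that $\|Z\|_T=O(e^{\beta T})$ with $\beta<\pi/\omega$. This is true for $\beta=1-\mu$. By Step 1, $H$ is $O(e^{(\beta-\eps)T})$ in $L^4$ on this set. The Fourier coefficients of $Z=\sum Z_n(t)e^{i\pi n\sigma/\omega}$ are real and satisfy
\[
Z_n'-\frac{\pi n}{\omega}Z_n=H_n .
\]
Integrate from $+\infty$ when $n>0$, which the growth bound permits, and from a fixed $t_0$ when $n<0$. We obtain $\|Z-Z_0\|_T=O(e^{\beta'T})$ whenever $\beta'\ge\beta-\eps$ and $\beta'>-\pi/\omega$. From $Z_0'=H_0$ we get $Z_0=O(e^{(\beta-\eps)t})$ if $\beta>\eps$, and $Z_0=a+O(e^{(\beta-\eps)t})$ if $\beta<\eps$. The case $\beta=\eps$ is avoided by increasing $\beta$ slightly.

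After finitely many repetitions, $\|Z-a\|_T=O(e^{-\eps'T})$. If $a=0$, further repetitions give $\|Z\|_T=O(e^{-\beta T})$ for every $\beta<\pi/\omega$. The $W^{1,4}$ estimate, applied to $Z-a$, makes these bounds pointwise. It remains to note that $\pi/\omega-\mu=(\pi-\delta)/\omega>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(c)}]
Compare the solution with the straight attached shock, by setting
\begin{equation}\label{planar}
\Phi=\varphi-\bar u_1x-\bar u_2y,\qquad \Psi=\psi-\bar j_2\,(y\cot\theta_w-x).
\end{equation}
Then $\Psi=0$ on the flat part of the wall. On $\sh$,
\begin{equation}\label{planar2}
\Phi=\lambda(\bar s)(f-\bar sy),\qquad \Psi=\bar j_2(f-\bar sy)=\bar\rho\bar s\,\Phi .
\end{equation}
So Lemma \ref{asym} applies, with $B=\int_0^1\cA(\bar\bu+t(\bu-\bar\bu))\,dt$.

For the strong type, $\mu<1$ by Lemma \ref{expo}. We obtain the stated expansion, where $A$ is a fixed positive multiple of $a$. For the weak type, $\mu>1$ while $F=O(|\zeta|)$, so $a=0$. Whenever $a=0$, \eqref{planar2} gives $f=\bar sy+O(1/y)$.

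Now take two distinct solutions of the same type, with $f>\hat f$ and coefficients $a$ and $\hat a$. By \eqref{diff}, the function $k$ for their difference is the quotient of the means of $\hat\rho\hat u_2$ and $u_\infty-\hat u_1$ over $[\hat f(y),f(y)]$. By Lemma \ref{far}, it satisfies the hypothesis of Lemma \ref{asym}. The coefficient of the difference is $a-\hat a$. Since $\inf_{\Gamma_b}(\varphi-\hat\varphi)>0$, the lemma forces $a-\hat a>0$. Hence $A$ is strictly decreasing in $d$. We have also shown that
\begin{equation}\label{oneweak}
\text{there is at most one solution of weak type.}\qedhere
\end{equation}
\end{proof}

\section{The free boundary problem (Proof of Theorem \ref{main}(a), (b))}\label{s5}

\subsection{The linearized problem}
For functions on $\overline\Omega$, or on one of its boundary curves, let $C^n_\beta$ be the Banach space of even functions with finite norm
\[
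\sum_{i\le n}\sup r^{i-\beta}|\nabla^iv|+\sup_{0<|z-z'|\le r(z)/2}r(z)^{n+\frac12-\beta}\,\frac{|\nabla^nv(z)-\nabla^nv(z')|}{|z-z'|^{1/2}} .
\]
Put $X=C^2_1(\Omega)$ and $Y=C^0_{-1}(\Omega)\times C^1_0(\Gamma_b)\times C^1_0(\sh)\times\R$. We consider two situations.
\begin{itemize}
\item[(i)] The domain $\Omega$ is that of a solution of strong type, $B=\cA(\bu)$, and $k=\rho f'$.
\item[(ii)] The function $f$ is a constant $x_0<\min b$, $B=\rho(0)I$, and $k=0$.
\end{itemize}
For $t\in[0,1]$, define $\cL_t:X\to Y$ by
\[
\cL_t\Phi=\Big(\Div(B\nabla\Phi),\ \ B\nabla\Phi\cdot(1,-b'),\ \ B\nabla\Phi\cdot(1,-f')-t\frac{d}{dy}(k\Phi),\ \ \Phi(P_1)\Big).
\]
This operator is bounded by Lemma \ref{local}, and both boundary operators are uniformly oblique.

\begin{lemma}\label{iso}
In both situations, $\cL_t$ is an isomorphism for every $t\in[0,1]$.
\end{lemma}

\begin{proof}
\textbf{1.} We claim that $\|\Phi\|_X\le C\|\cL_t\Phi\|_Y$, with $C$ independent of $t$. If not, there are $t_n\to t$ and $\Phi_n$ with $\|\Phi_n\|_X=1$ and $\cL_{t_n}\Phi_n\to0$. By the rescaled Schauder estimates for oblique problems \cite[\S6.7]{GT}, there are $z_n\in\overline{\Omega^+}$ with $|\Phi_n(z_n)|\ge c_0r(z_n)$.

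Suppose that a subsequence of $z_n$ is bounded. In the limit we obtain $\Phi\in X$ with $\Phi\ne0$ and $\cL_t\Phi=0$. Let $\Psi$ be the odd function with $\nabla^\perp\Psi=B\nabla\Phi$. Integrating the boundary conditions from $y=0$ gives \eqref{RH}, with $tk$ in place of $k$. Since $\Phi(P_1)=0$, Lemma \ref{sign} shows that $\Phi\equiv0$. This is a contradiction.

Suppose that $r_n=r(z_n)\to\infty$. A subsequence of $\Phi_n(r_n\,\cdot)/r_n$ converges to a nonzero function $\Phi$ on the limiting sector, with $|\nabla\Phi|\le C$ and $|\Phi(z)|\le C|z|$. By Lemma \ref{far}, it solves the homogeneous problem with constant coefficients. Normalize $\Psi$ to vanish at the vertex. Then $F$ in \eqref{zeta} is holomorphic for $0<\arg\zeta<\omega$, and $\zeta^{-\mu_t}F$ is real on both rays. Here
\[
\mu_t=\frac1\omega\arctan\frac{t\bar s}\kappa\in[0,1)
\]
in situation (i), by Lemma \ref{expo}, and $\mu_t=0$ in situation (ii). As a function of $w=\zeta^{\pi/\omega}$, the product $\zeta^{-\mu_t}F$ extends by reflection to $\mathbb C\setminus\{0\}$. It is bounded by $C|w|^{(1-\mu_t)\omega/\pi}$, and this exponent lies in $(0,1)$. So it vanishes, which is again a contradiction.

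\textbf{2.} By the method of continuity, it remains to show that $\cL_0$ is onto. Given data in $Y$, cut off the first three components in $R<|y|<2R$. The total flux of the truncated data is $O(R)$. Cancel it by adding to the first component an even bump function of size $O(1/R)$, supported in the same region. The new data are bounded in $Y$ uniformly in $R$.

The Lax--Milgram theorem gives a solution of this conormal problem with $\nabla\Phi\in L^2$. It is unique up to a constant, hence even, and the fourth component fixes the constant. Local estimates give $|\nabla\Phi|\le C_R/r$, together with the corresponding higher bounds. So $\Phi\in X$. By Step 1, its norm is bounded independently of $R$. Letting $R\to\infty$ along a subsequence gives a solution for the original data.
\end{proof}

\subsection{Local solvability}

\begin{lemma}\label{open}
Suppose that a solution of strong type exists for the parameters $(m,\theta,d)$, where $\theta<\tdet(m)$. Then one exists for all nearby parameters. The solutions, and the quantity $\sup q$, depend continuously on the parameters.
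\end{lemma}

\begin{proof}
Denote the given objects by $f,\varphi,\Omega$, and the given wall by $x=b(y)$. Let $\chi=\chi_0((x-f)/\ell)$, where $\chi_0$ is smooth, equal to $1$ on $[0,\frac13]$ and to $0$ on $[\frac23,1]$. For a nearby wall $\tilde b$ in the family and a small $g\in C^2_1(\R)$, the map
\[
T(x,y)=\big(x+\chi g+(1-\chi)(\tilde b-b),\ y\big)
\]
is a diffeomorphism of $\Omega$ onto the domain between $\tilde f=f+g$ and $\tilde b$. For small $\phi\in X$, put $\tilde\varphi=(\varphi+\phi)\circ T^{-1}$ and $\tilde\bj=\bj(\nabla\tilde\varphi)$. We must solve
\begin{equation}\label{nonlin}
\begin{gathered}
\Div\tilde\bj=0,\qquad \tilde\bj\cdot(1,-\tilde b')=0\ \text{ on the wall},\qquad \tilde f(0)=\tilde b(0)-\tilde d,\\
\tilde\bj\cdot(1,-\tilde f')=\tilde m\quad\text{and}\quad \tilde\varphi=\tilde u_\infty\tilde f\quad\text{on the shock}.
\end{gathered}
\end{equation}
Pulled back by $T$, these equations define a map from a neighborhood of $0$ in $X\times C^2_1(\R)$ to $Y\times C^2_1(\R)$. The map and its derivative in $(\phi,g)$ are jointly continuous in $(\phi,g)$ and the parameters.

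To compute the derivative at the given solution, put $\Phi=\phi-\chi gu_1$. By Lemma \ref{local}, $\chi u_1\in C^2_0$, so this is an invertible change of unknowns. The first three equations linearize to $\Div(\cA\nabla\Phi)$, $\cA\nabla\Phi\cdot(1,-b')$ and $g(0)$. Since $\Div\bj=0$, we have $\partial_x\bj\cdot(1,-f')=-\frac d{dy}j_2$ along $\sh$. So the two shock conditions linearize to
\[
\cA\nabla\Phi\cdot(1,-f')-\frac d{dy}(j_2g)\qquad\text{and}\qquad \Phi-\lambda(f')g .
\]
We use the last expression to eliminate $g$. As $j_2/\lambda(f')=\rho f'$, what remains is $\cL_1$. By Lemma \ref{iso}, the implicit function theorem applies. The new velocity is uniformly close to the old one. So it is uniformly subsonic, and it is of strong type by Lemma \ref{far}.
\end{proof}

\begin{lemma}\label{start}
Fix $b$ and $d$ with $x_0:=b_0-d<\min b$. For all small $m>0$, we have $\theta_w<\tdet$, and there is a solution of strong type with detached distance $d$ and $\sup q=O(m)$. As $m\to0$,
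\begin{equation}\label{limit}
\frac{u_\infty}{m}(f-x_0)\to\phi_0(x_0,\cdot)\quad\text{in }C^2_1(\R),
\end{equation}
where $\phi_0$ solves $\cL_0\phi_0=(0,0,1,0)$ in situation {\rm(ii)}.
\end{lemma}

\begin{proof}
We seek $f=x_0+g$ and $\varphi=u_\infty x_0+m\phi$. With $\mathbf J=\rho(m|\nabla\phi|)\nabla\phi$, the equations become
\begin{gather*}
\Div\mathbf J=0,\qquad \mathbf J\cdot(1,-b')=0\ \text{ on the wall},\qquad \phi(f(0),0)=0,\\
\mathbf J\cdot(1,-g')=1\quad\text{and}\quad u_\infty g=m\phi\quad\text{on the shock}.
\end{gather*}
Pull them back to $\{x_0<x<b(y)\}$ as in the previous proof. They make sense at $m=0$, where $(\phi_0,0)$ is a solution. The derivative there is triangular, with diagonal entries $\cL_0$ and $\sqrt{2B_0}\,{\rm Id}$. The implicit function theorem gives solutions for small $m$, together with \eqref{limit}.

These solutions have $\sup q=O(m)$ and $\bar s=O(m)$, whereas $\rho_\infty=m/u_\infty$. So $\Theta'(\bar s)>0$ by Lemma \ref{expo}. Hence $\theta_w<\tdet$, and the solution is of strong type.
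\end{proof}

\subsection{Continuation}

\begin{proof}[Proof of Theorem \ref{main}{\rm(a), (b)}]
The necessity of $\theta_w\le\tdet$ and the division into two types are contained in Lemma \ref{far}. Uniqueness and the disjointness of the shocks are contained in Proposition \ref{order}.

Let $\mathcal P=\{(m,\theta):0<m<m_*,\ 0<\theta<\tdet(m)\}$. This set is open and connected. For $p\in\mathcal P$, let $\mathcal D(p)$ be the set of detached distances of the solutions of strong type past the body $b^\theta$. For $d\in\mathcal D(p)$, put $Q(d)=\sup|\bu_d|$. By Lemma \ref{open} and uniqueness, $\mathcal D(p)$ is open and $Q$ is continuous. By Proposition \ref{order} and \eqref{supq}, $Q$ is nonincreasing.

\textbf{1.} \emph{If $\mathcal D(p)$ is nonempty, it is an interval $(d_*,\infty)$ with $d_*>0$.} Let $d_1\in\mathcal D(p)$. The solutions of strong type with $d\ge d_1$ satisfy $\sup q\le Q(d_1)<q_*$. By (C), a finite limit of such distances is the distance of a solution. That solution cannot be of weak type, by Proposition \ref{order}. So $\mathcal D(p)\cap[d_1,\infty)$ is open and closed in $[d_1,\infty)$. The inequality $d_*>0$ follows from \eqref{dlow}. We also note that $Q(d)=q_{\rm st}$ for large $d$, by Lemma \ref{large}.

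\textbf{2.} \emph{The set $\mathcal D(p)$ is nonempty for every $p\in\mathcal P$.} The set $\mathcal P'$ of those $p$ for which this holds is nonempty by Lemma \ref{start}, and open by Lemma \ref{open}. Let $p_n\in\mathcal P'$ converge to $p=(m,\theta)$, where $0<m<m_*$ and $0<\theta\le\tdet(m)$. Fix $q_1$ between $|\bU(s_{\rm det})|$ and $q_*$, the polar being that of $m$. Then $q_{\rm st}(p_n)<q_1$ for large $n$. Let $\bar d$ be given by Lemma \ref{large} for $q_1$ and a compact neighborhood of $p$.

Fix a large $n$, and consider the set of $d\in\mathcal D(p_n)\cap[\bar d,\infty)$ with $Q(d)=q_{\rm st}(p_n)$. It is nonempty by Step 1. It is closed by (C), because a solution with $\sup q\le q_{\rm st}$ is of strong type. It is relatively open in $[\bar d,\infty)$: nearby solutions exist and have $Q\le q_1$, so Lemma \ref{large} applies to them. Hence it is all of $[\bar d,\infty)$.

Now let $n\to\infty$ with $d\ge\bar d$ fixed. By (C), we obtain a solution for $p$ with detached distance $d$. If $p\in\mathcal P$, it satisfies $\sup q\le q_{\rm st}(p)$, so it is of strong type. Thus $\mathcal P'$ is closed in $\mathcal P$, and $\mathcal P'=\mathcal P$. The same limit with $\theta=\tdet(m)$ gives solutions at the detachment angle for all large $d$. This completes the proof of (a).

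\textbf{3.} Let $\theta_w<\tdet$ and $Q_*=\lim_{d\downarrow d_*}Q(d)\le q_*$. Suppose that $Q_*<q_*$. By (C), every sequence $d\downarrow d_*$ has a subsequence along which $(f_d,\bu_d)$ converges to a solution with detached distance $d_*$. Since $d_*\notin\mathcal D(p)$, this solution is of weak type. By \eqref{oneweak} it is the only one, so the whole family converges. This is case (W).

Conversely, suppose that a solution of weak type exists. By Proposition \ref{order} and \eqref{supq}, its supremal speed bounds $Q(d)$ for all $d>d_*$. So $Q_*<q_*$. Therefore, if $Q_*=q_*$, there is no solution of weak type, and \eqref{supq} shows that case (S) holds.
\end{proof}

\section{Convexity of detached shocks (Proof of Theorem \ref{main}(d))}\label{s6}

In this section $b$ is convex, so that $b(y)\ge|y|\cot\theta_w$, and $\theta_w<\tdet$.

\begin{lemma}\label{unimodal}
For every solution, one of the following holds.
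\begin{itemize}
\item[(I)] The slope $f'$ is strictly increasing on $[0,\infty)$.
\item[(II)] For some $y_1>0$, it increases strictly on $[0,y_1]$ and decreases strictly on $[y_1,\infty)$.
\end{itemize}
\end{lemma}

\begin{proof}
The speed on the upper half of the shock is an increasing function of $f'$. Suppose that $z_1,z_2,z_3$ are points of this half, in order of increasing height, with
\[
q(z_2)<\nu<\min\{q(z_1),q(z_3)\}.
\]
We may assume that $\nu\ne|\bar\bu|$. In what follows, components are taken in $\overline{\Omega^+}$. By symmetry, a local extremum of $q$ in this set is one in $\overline\Omega$.

Every component of $\{q>\nu\}$ meets the wall. Indeed, a bounded component contains a local maximum, which lies on $\Gamma_0$ by Lemma \ref{speed}. If a component is unbounded, then $|\bar\bu|>\nu$, and it contains all points of large height. So $z_1$ and $z_3$ are joined to $\Gamma_b\setminus\{P_0\}$ by paths in $\{q>\nu\}$.

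The first path separates $z_2$ from $P_0$, and the second separates $z_2$ from infinity. Thus the component of $\{q<\nu\}$ containing $z_2$ is bounded and does not contain $P_0$. It contains a local minimum of $q$, contrary to Lemma \ref{speed}. So no such three points exist.

Next, $f'$ is not constant on any interval. Otherwise $\bu$ would be constant on an arc of the shock. Extending $(u_1,-u_2)$ by this constant across the arc would give a nonconstant quasiregular map that is not open. Since $f'(0)=0<f'(y)$ for $y>0$, the lemma follows.
\end{proof}

\begin{lemma}\label{touch}
In case {\rm(II)}, $\inf_{y\ge0}\,(f(y)-\bar sy)>0$.
\end{lemma}

\begin{proof}
In case (II), $f'$ crosses the value $\bar s$ exactly once, at some $y_0\in(0,y_1)$. There $f-\bar sy$ attains its minimum $t$. Suppose that $t\le0$. With $\Psi$ from \eqref{planar}, put $w=\Psi-\bar j_2t$. This function solves \eqref{eq}. Its boundary values in $\Omega^+$ are
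\[
\bar j_2(f-\bar sy-t),\qquad \bar j_2(b-y\cot\theta_w-t),\qquad \bar j_2(x-t)
\]
on the shock, the wall and the axis, respectively. All three are nonnegative, and the last is positive.

Since $w=o(y)$ at infinity, the maximum principle gives $w+\eps y\ge0$ for every $\eps>0$. Hence $w>0$ in $\Omega^+$. At the point $(f(y_0),y_0)$ we have $w=0$ and $\bu=\bU(\bar s)=\bar\bu$, so $\nabla w=0$. This contradicts Hopf's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(d)}]
By Lemma \ref{touch} and part (c), case (II) can occur only for a solution of strong type with $A(d)>0$. It also requires $f(0)>0$, that is, $d<b_0$. In particular, a shock of weak type is strictly convex. (For the bodies considered in \cite{E2}, this last fact follows from the injectivity proved there.)

In case (I), $f-\bar sy$ is decreasing, so a solution of strong type has $A(d)\le0$. Thus $f_d$ is strictly convex if and only if $A(d)\le0$. Let $d_c$ be the supremum of the set $\{d_*\}\cup\{d:A(d)>0\}$. Then $d_c\le\max\{d_*,b_0\}$. Since $A$ is decreasing, (II) holds for $d_*<d<d_c$, and (I) holds for $d>d_c$. If $d_c>d_*$, then $f_{d_c}$ is a limit of convex functions, so (I) holds for it as well.
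\end{proof}

\section{Large Mach numbers (Proof of Theorem \ref{main}(e))}\label{s7}

\begin{proof}[Proof of Theorem \ref{main}{\rm(e)}]
\textbf{1.} By Lemma \ref{start} and \eqref{dlow}, $\theta_w<\tdet$ for small $m$, and $d_*\to b_0-\min b$. Lemma \ref{start} also shows that $q_{\rm st}\to0$.

Let $b$ be convex. Then $\min b=b_0$, so $d_*\to0$ and $\limsup d_c\le b_0$. Fix $d\in(0,b_0)$, so that $x_0=b_0-d>0$. We show that $f_d$ is not convex for small $m$. This will prove that $d_c\to b_0$. By \eqref{limit}, it is enough to show that $\phi_0(x_0,\cdot)$ is not convex.

Let $\psi_0$ be the odd function with $\nabla^\perp\psi_0=\rho(0)\nabla\phi_0$. It is harmonic, equal to $y$ on $\{x=x_0\}$, and zero on $\Gamma_b$. The function
\[
w=\psi_0-y+(x-x_0)\tan\theta_w
\]
is $O(r)$. It vanishes on $\{x=x_0\}$, and it equals $-x_0\tan\theta_w$ on the upper flat part of the wall. These two lines bound a sector of opening $\omega_0=\frac\pi2-\theta_w$. Let $\vartheta$ be the polar angle about its vertex, measured from $\{x=x_0\}$. Separation of variables gives
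\[
w=-\frac{x_0\tan\theta_w}{\omega_0}\,\vartheta+O(r^{-\pi/\omega_0}),
\]
with the corresponding estimate for the gradient. Therefore
\[
\rho(0)\,\partial_y\phi_0(x_0,y)=-\partial_x\psi_0(x_0,y)=\tan\theta_w\Big(1+\frac{x_0}{\omega_0y}+O(y^{-2})\Big).
\]
This approaches its limit from above, so it is not nondecreasing.

\textbf{2.} Suppose that $\cot^2\theta_w>\frac{\gamma-1}2$. By \eqref{hyp}, $\theta_w<\Theta(s_*)$ for small $m$. Then $\bu_{\rm wk}$ is supersonic, and case (S) holds.

\textbf{3.} Suppose that $\sup(b')^2<\frac{\gamma-1}2$. Then we can choose $q_1$ with
\begin{equation}\label{q1}
\sqrt{2B_0}\,\sup\frac{|b'|}{\sqrt{1+(b')^2}}<q_1<q_* .
\end{equation}
Assume that case (S) holds for a sequence $m_n\to0$. For each $n$, the continuous function $Q$ takes all values between $q_{\rm st}$ and $q_*$. So for large $n$ there is a solution with $\sup q=q_1$. By \eqref{supq}, this value is attained at a point $z_n=(b(y_n),y_n)\in\Gamma_0$. The constants in Lemma \ref{local} are independent of $n$.

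We claim that the gap $\ell_n$ at height $y_n$ tends to zero. Otherwise, along a subsequence, $\nabla^2\psi$ is bounded on a neighborhood of $z_n$ of fixed size. On that neighborhood $|\psi|\le Cm_n$, by Lemma \ref{signs}. Interpolation gives $\nabla\psi(z_n)\to0$, contrary to $q(z_n)=q_1$.

Now translate $z_n$ to the origin and dilate by $1/\ell_n$. By Lemma \ref{local}, a subsequence of the velocities converges in $C^1$ on a strip $|y|<c_0$, up to both the wall and the shock. The limiting wall is straight, with slope $dx/dy$ at most $\sup|b'|$ in absolute value. The limiting speed attains its maximum $q_1$ on this wall, where its normal derivative vanishes. As in Lemma \ref{speed}, Hopf's lemma shows that the limiting velocity is a constant $\mathbf v$. It is parallel to the wall, and $|\mathbf v|=q_1$.

On the shock, $(S_4)$ implies $(\bj-(m_n,0))\cdot(\bu-(u_\infty,0))=0$. In the limit this becomes $q_1^2=\sqrt{2B_0}\,v_1$. Since $\mathbf v$ is parallel to the wall,
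\[
q_1\le\sqrt{2B_0}\,\sup\frac{|b'|}{\sqrt{1+(b')^2}},
\]
which contradicts \eqref{q1}. So case (W) holds for all small $m$.
\end{proof}

\end{document}
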